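\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{times}

\theoremstyle{definition} \newtheorem{definition}{Definition}[section]
\newtheorem{question}{Question}
\theoremstyle{plain} \newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{conjecture}[definition]{Conjecture}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\mfX}{\mathfrak{X}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\St}{St}

\title{Primitive coherent configurations with more than $\exp(n^{\eps})$ automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Babai conjectured that, for every $\eps>0$, a sufficiently large primitive
coherent configuration (PCC) with $n$ vertices and at least $\exp(n^\eps)$
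automorphisms is a Cameron scheme. He proved this for $\eps>1/2$, and Sun and
Wilmes proved it for $\eps>1/3$. Eberhard disproved it for $\eps\le 1/8$ and
proposed enlarging the class of exceptions to the ``Cameron sandwiches.''

We prove the corrected statement for every $\eps>0$: a PCC that is not a
Cameron sandwich has at most $\exp(\exp(O(\log^{2/3}n)))$ automorphisms. With
Eberhard's results, it follows that Babai's conjecture holds exactly when
$\eps>1/8$. We also obtain Cameron's classification of primitive permutation
groups, down to the same threshold, without the Classification of Finite Simple
Groups.

The proof combines a nearly optimal bound on distinguishing numbers with a
study of abelian groups of automorphisms acting on pairs of vertices whose
neighborhoods are as close as possible.
\end{abstract}

\section{Introduction}

Let $V$ be a set of $n$ vertices. A (homogeneous) \emph{coherent configuration}
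$\mfX$ on $V$ is a coloring $c$ of $V\times V$ with three properties: the
diagonal is a color class; the color $i=c(u,v)$ determines the color
$i^*=c(v,u)$; and the number of vertices $w$ with prescribed colors $c(u,w)$
and $c(w,v)$ depends only on those colors and on $c(u,v)$. The pairs of color
$i$ form a regular digraph, whose out-degree we denote by $n_i$. The
configuration is \emph{primitive} (a PCC) if this digraph is connected for
every off-diagonal color. Automorphisms preserve each color. The orbits on
$V\times V$ of a primitive permutation group $G$ form a PCC $\mfX(G)$; such
PCCs are called \emph{Schurian}.

Babai~\cite{babai-cc} showed in 1981 that a PCC with at least three colors has
at most $\exp(O(n^{1/2}\log^2n))$ automorphisms. Sun and Wilmes~\cite{sw}
lowered the bound to $\exp(O(n^{1/3}\log^{7/3}n))$, with the complete,
triangular and lattice graphs as the only exceptions. To our knowledge, this is
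the best previous bound for general PCCs. We replace the exponent $1/3$ by
$o(1)$. The exceptions are described in Definition~\ref{def:sandwich}.

\begin{theorem}\label{thm:main}
If $\mfX$ is a PCC that is not a Cameron sandwich, then
\[
|\Aut(\mfX)|\le \exp\bigl(\exp(O(\log^{2/3}n))\bigr).
\]
\end{theorem}

The theorem settles the following conjecture, stated in this form in~\cite{sw}.

\begin{conjecture}[Babai]\label{conj:babai}
Let $\eps>0$. If $n$ is sufficiently large, then every PCC on $n$ vertices with
at least $\exp(n^\eps)$ automorphisms is a Cameron scheme.
\end{conjecture}

Eberhard~\cite{eberhard} constructed counterexamples for $\eps\le1/8$. He
conjectured instead that every PCC with more than quasipolynomially many
automorphisms is a Cameron sandwich, and Eberhard and Muzychuk~\cite{em}
verified this for fusions of tensor powers of Johnson schemes with bounded
parameters. Theorem~\ref{thm:main} shows that Conjecture~\ref{conj:babai} holds
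for all $\eps>0$ once ``scheme'' is replaced by ``sandwich.'' It does not reach
the quasipolynomial threshold.

\subsection{Exceptional coherent configurations}\label{sec:exceptional}

\begin{definition}[Eberhard]\label{def:sandwich}
Let $m\ge2k$, and let $V$ consist of the $d$-tuples of $k$-subsets of an
$m$-set. The \emph{profile} of a pair $(x,y)$ is the vector
$(|x_1\setminus y_1|,\dots,|x_d\setminus y_d|)$. A coherent configuration on
$V$ is a \emph{Cameron sandwich} if the profile determines the color, and the
color determines the profile up to the order of its entries. It is a
\emph{Cameron scheme} if the colors are the orbits of a subgroup of $S_d$ on
profiles.
\end{definition}

In a primitive sandwich with $n>2$ we have $m>2k$, since otherwise the profile
$(k,\dots,k)$ would be a perfect matching. The pairs whose profile sums to $1$
form a Cartesian power of the Johnson graph $J(m,k)$, so
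$S_m^d\le\Aut(\mfX)\le S_m\wr S_d$. In particular, a Schurian primitive
sandwich is a Cameron scheme.

\begin{corollary}\label{cor:range}
\begin{enumerate}
\item[(a)] A PCC that does not come from a complete, triangular or lattice
graph has at most $\exp(O(n^{1/3}\log n))$ automorphisms.
\item[(b)] Conjecture~\ref{conj:babai} holds if and only if $\eps>1/8$.
\end{enumerate}
\end{corollary}

\begin{proof}
The primitive sandwiches with $kd\le2$ are the three families in~(a), and
$kd\ge3$ gives $m!^d\,d!\le\exp(O(n^{1/3}\log n))$. For~(b),
Eberhard~\cite[Proposition~1.8]{eberhard} deduces from his conjecture that
non-Schurian PCCs have at most $\exp(O(n^{1/8}\log n))$ automorphisms. The role
of the conjecture there is to reduce to Cameron sandwiches, which
Theorem~\ref{thm:main} does in this range. The counterexamples
are~\cite[Theorem~1.6]{eberhard}.
\end{proof}

\subsection{Primitive permutation groups}

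Cameron~\cite{cameron} determined the primitive groups of more than
quasipolynomial order using the Classification of Finite Simple Groups (CFSG).
Sun and Wilmes recovered his list without CFSG above
$\exp(O(n^{1/3}\log^{7/3}n))$. We recover it above $\exp(n^{o(1)})$, using
neither CFSG nor the Odd Order Theorem.

\begin{corollary}\label{cor:group}
Let $G$ be a primitive permutation group of degree $n$. Then either
$|G|\le\exp(\exp(O(\log^{2/3}n)))$, or $A_m^d\le G\le S_m\wr S_d$ in the action
on $d$-tuples of $k$-subsets of an $m$-set, for some $m,k,d$.
\end{corollary}

\subsection{Distinguishing number and motion}

Let $D(u,v)$ be the number of vertices $w$ with $c(w,u)\ne c(w,v)$, and let $D$
be its minimum over distinct $u,v$. Every nonidentity automorphism moves at
least $D$ vertices. Moreover, some set of $O((n/D)\log n)$ vertices
distinguishes all pairs~\cite[Lemma~5.4]{babai-cc}, and is therefore a
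\emph{base}: its pointwise stabilizer is trivial. Number the colors so that
$n_1=\max_i n_i$.

\begin{theorem}\label{thm:dist}
Every PCC satisfies $D\ge 2^{-10\sqrt{\log n}}\,(n-n_1)$.
\end{theorem}

Since $D\le2(n-n_1)$, this is optimal up to a factor $n^{o(1)}$. For
$n-n_1=\Omega(n)$ the previous bound was
$D=\Omega(n^{2/3}\log^{-1/3}n)$, which was the bottleneck in~\cite{sw}. We also
obtain a nearly linear bound on the \emph{motion}, the least number of vertices
moved by a nonidentity automorphism.

\begin{theorem}\label{thm:motion}
A PCC that is not a Cameron sandwich has motion at least
$n\exp(-O(\sqrt{\log n}))$.
\end{theorem}

\subsection{Relation to strongly regular and distance-regular graphs}

Stronger bounds are known for special classes. Dbouk, Germany, Mouawad and
Najem~\cite{dgmn} and, independently, Novotn\'y~\cite{novotny} recently proved
that primitive strongly regular graphs have $n^{O(\log n)}$ automorphisms,
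apart from the triangular and lattice graphs and their complements. Outside the
known exceptions, Kivva proved linear motion for PCCs with four
colors~\cite{kivva4} and for distance-regular graphs of bounded
diameter~\cite{kivva}. Pyber and Skresanov~\cite{ps} proved motion
$\Omega(n/\log^6n)$ for distance-regular graphs of any diameter, again with
known exceptions. We make no assumption on the number of colors, and we do not
use these results.

\subsection{Asymptotic notation}

Logarithms are to base $2$ and implied constants are absolute. We write
$X=Y\pm Z$ for $|X-Y|\le Z$. We use the parameters
\[
M=2^{\ell},\qquad \zeta=M^{-B},\qquad \eta=2^{-(A\log n)/\ell},
\]
with $\ell=\log^{1/3}n$ for Theorem~\ref{thm:main} and $\ell=\log^{1/2}n$ for
Theorem~\ref{thm:motion}. Here $B$ is a large constant, $A$ is a constant that
is large in terms of $B$, and $n$ is large in terms of both. In either case
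$\eta\le M^{-A}$.

\section{Structure theory of primitive coherent configurations}\label{sec:structure}

A \emph{color function} is a function on $V\times V$ that is constant on each
color class. By coherence, matrix products of color functions are color
functions. The \emph{constituent graph} $Y$ of an off-diagonal color $i$ is the
undirected graph whose \emph{arcs} are the pairs of color $i$ or $i^*$. It is
connected and regular, and we denote its degree by $\Delta$. The word
``neighbor'' always refers to a constituent graph.

Like Sun and Wilmes, we treat separately the case in which one color dominates.
Call $\mfX$ \emph{sparse} if it has at least three colors and
$\nu:=n-n_1\le\eta n$. Color $1$ is then symmetric, and we call its pairs
\emph{generic}. Let $N(x)$ be the set of the $\nu$ vertices that are not
generic to $x$; \textbf{this set contains $x$}. Let $\mu=|N(x)\cap N(y)|$ for a
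generic pair $(x,y)$. Put
\[
\delta(x,y)=|N(x)\setminus N(y)|,\qquad \delta=\min_{x\ne y}\delta(x,y).
\]
Then $\delta(x,y)$ is a symmetric color function obeying the triangle
inequality.

\begin{lemma}\label{lem:sparse}
Let $\mfX$ be a sparse PCC and $Y$ any constituent graph.
\begin{enumerate}
\item[(a)] A vertex outside $N(x)$ has at most $2\nu\Delta/n\le2\eta\Delta$
neighbors in $N(x)$.
\item[(b)] $Y$ has diameter at most $M/4$, and every set $Z$ of at most $n/2$
vertices is left by at least $\Delta|Z|/M$ arcs.
\item[(c)] $\nu\le M\delta$ and $\mu\le2\nu^2/n$. Hence $\mu\le2\eta M\delta$
and $\mu\le2M^2\delta^2/n$.
\item[(d)] Fix $x$. If $q$ is a uniform neighbor of $x$ and $b$ is uniform in
$N(q)\setminus N(x)$, then $b$ is uniform in $V\setminus N(x)$.
\end{enumerate}
\end{lemma}

Part~(b) and Theorem~\ref{thm:dist} have a common source, which is proved in
Section~\ref{sec:dist}: if every vertex of a set has almost all of its
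neighbors in the set, then no vertex is far from the set.

\begin{definition}
If $\delta(q,x)=\delta$, the set $P(q,x)=N(q)\setminus N(x)$ is a \emph{petal}.
A petal is \emph{clique-like} if fewer than $\zeta\delta^2$ of its $\delta^2$
ordered pairs are generic.
\end{definition}

For example, take a Johnson scheme with $m$ much larger than $k$. The sets $q$
and $x$ then differ in one point, and all members of $P(q,x)$ contain the point
of $q\setminus x$. So petals contain no generic pairs. We prove a converse.

\begin{theorem}\label{thm:geometry}
Let $\mfX$ be a sparse PCC with a clique-like petal. Then either $\mfX$ is a
Cameron sandwich, or $\log|\Aut(\mfX)|\le\eta^{-2}$ and the motion is at least
$\eta^2n$.
\end{theorem}

\begin{proof}[Overview of proof]
The clique-like petals extend to cliques, which we regard as points. Each
vertex becomes a set of points. If the group is large, two of the points are
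nearly interchangeable. We express this by the smallness of two sums of
squares, which coherence transfers from one edge to every edge of a constituent
graph. That graph must then be a Cartesian power of a Johnson graph. The
details are in Section~\ref{sec:geometry}.
\end{proof}

\section{Overview of the analysis of automorphisms}

When no petal is clique-like, we bound the abelian subgroups of $\Aut(\mfX)$.

\begin{proposition}\label{prop:abelian}
Let $\mfX$ be a sparse PCC with no clique-like petal.
\begin{enumerate}
\item[(a)] The motion of $\mfX$ is at least $\zeta n/(4M^3)$.
\item[(b)] If $\ell=\log^{1/3}n$, then every abelian subgroup of $\Aut(\mfX)$
has a base of size at most $\eta^{-2}\log n$.
\end{enumerate}
\end{proposition}

\begin{proof}[Overview of proof]
Let $\delta(q,x)=\delta$. In an abelian group, the orbit of $q$ under the
stabilizer of $x$ and the orbit of $x$ under the stabilizer of $q$ have all
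cross distances equal to $\delta$. Since $\delta$ is minimal, fixing $x$ and a
typical $b\in P(q,x)$ then fixes $q$, for at least one ordering of the pair. As
petals are not clique-like, $q$ has a large part of its petal outside
$N(x)\cup N(b)$. We can therefore iterate, and the effect of fixing vertices
grows geometrically. The details are in Section~\ref{sec:abelian}.
\end{proof}

Babai~\cite{babai-srg} observed that the corresponding problem for strongly
regular graphs reduces to abelian subgroups. In Section~\ref{sec:groups} we
prove the following CFSG-free reduction.

\begin{lemma}\label{lem:reduction}
Let $G\le S_n$ and $a\ge2$. If every abelian subgroup of $G$ has order at most
$2^a$, then $\log|G|\le a^4\,2^{O(\sqrt{\log n})}$.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:motion}]
A PCC with two colors is a Cameron sandwich, so $\mfX$ has at least three. If
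$\mfX$ is not sparse, then $D\ge\eta^2n$ by Theorem~\ref{thm:dist}. If $\mfX$
is sparse, apply either Theorem~\ref{thm:geometry}, or
Proposition~\ref{prop:abelian} together with Lemma~\ref{lem:reduction}. With
$\ell=\log^{1/3}n$, every case gives
$\log|\Aut(\mfX)|\le\eta^{-O(1)}=2^{O(\log^{2/3}n)}$. With $\ell=\log^{1/2}n$,
every case gives motion at least $\eta^2n=2^{-O(\sqrt{\log n})}n$.
\end{proof}

\section{Diameter and distinguishing number}\label{sec:dist}

Let $Y$ be a constituent graph of any PCC. Write $B_r(v)$ for the ball of
radius $r$ about $v$. Distance in $Y$ is a color function, so
$\beta(r)=|B_r(v)|$ does not depend on $v$. The first lemma is a local form of
the expansion bound of Babai and Szegedy~\cite{bs}, which Pyber and
Skresanov~\cite{ps} extended to coherent configurations. The proof is theirs.

\begin{lemma}\label{lem:poincare}
Let $U\subseteq V$, $v\in V$ and $r\ge1$. Let $E$ be the number of arcs from
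$U\cap B_{2r}(v)$ to $V\setminus U$. Then
\[
|B_r(v)\cap U|\,|B_r(v)\setminus U|\le 2r\beta(2r)E/\Delta .
\]
In particular, if $Y$ has diameter at most $r$ and $|U|\le n/2$, then at least
$\Delta|U|/(4r)$ arcs leave $U$.
\end{lemma}

\begin{proof}
For each ordered pair at distance at most $2r$, send a unit of flow, divided
equally among the shortest paths. The number of shortest paths is a color
function. The load on an arc is thus an entry of a sum of products of three
color functions. It is also unchanged by reversing the arc, so all arcs carry
the same load. The total load is at most $2rn\beta(2r)$, so each arc carries at
most $2r\beta(2r)/\Delta$. A shortest path from $B_r(v)\cap U$ to
$B_r(v)\setminus U$ stays in $B_{2r}(v)$, and so uses one of the $E$ arcs.
\end{proof}

We next find a ball missing $U$ at every scale, as in the study of spheres in
doubling spaces~\cite{tessera}. We have no doubling hypothesis, but the product
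of the doubling ratios over all scales is at most $n$.

\begin{lemma}\label{lem:holes}
Let $0<\theta\le2^{-10\sqrt{\log n}}$. Let $U$ be a nonempty set in which each
vertex has at most $\theta\Delta$ neighbors outside $U$. Then every vertex is
within distance $r(\theta):=4\cdot2^{8\log n/\log(1/\theta)}$ of $U$.
\end{lemma}

\begin{proof}
Put $J=\lfloor8\log n/\log(1/\theta)\rfloor+2$, so that
$2^{J+1}\le\theta^{-1/2}$. Suppose $y$ has distance at least $2^J$ from $U$.
Let $v\in U$ be nearest to $y$, and put $u(r)=|B_r(v)\cap U|$.

For $r=4,8,\dots,2^J$, let $z$ be at distance $r/2$ from $v$ on a shortest path
to $y$. Then $z$ has distance $r/2$ from $U$, so
$B_{r/4}(z)\subseteq B_r(v)\setminus U$. By Lemma~\ref{lem:poincare},
\[
1\le 2r\theta\cdot\frac{u(2r)}{u(r)}\cdot\frac{\beta(2r)}{\beta(r/4)}.
\]
Multiply these $J-1$ inequalities. The two ratios telescope to at most $n$ and
$n^3$, so $1\le\theta^{(J-1)/2}n^4$. This contradicts the choice of $J$.
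\end{proof}

The \emph{cells} of a vertex $w$ are the sets $\{v:c(w,v)=j\}$. Suppose the set
$U$ of Lemma~\ref{lem:holes} is a cell of $w$. All its vertices are equally far
from $w$, so every vertex is within distance $2r(\theta)$ of $w$. Every color
occurs at $w$, so $Y$ has diameter at most $2r(\theta)$.

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
Let $\theta=2^{-10\sqrt{\log n}}$; we may assume $D<\theta n$. Let $Y$ be the
constituent graph of a pair attaining $D$. The number of arcs joining different
cells of $w$ is independent of $w$, so it equals $\Delta D$. Hence some cell
$U$ is left by fewer than $\theta\Delta|U|$ arcs. By coherence these arcs are
shared equally among the vertices of $U$. So $Y$ has diameter at most
$2r(\theta)$. All cells but the largest have size at most $n/2$, and
Lemma~\ref{lem:poincare} gives $D\ge(n-n_1)/(8r(\theta))\ge\theta(n-n_1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
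At most $\nu\Delta$ arcs enter $N(x)$, and they are shared equally among the
$n_1\ge n/2$ vertices outside it. This proves~(a), and counting the same way
gives $\mu n_1\le\nu^2$. By~(a), Lemma~\ref{lem:holes} applies to the cell
$V\setminus N(x)$ with $\theta=2\eta$. The diameter is therefore at most
$8\cdot2^{9\ell/A}\le M/4$, and (b) follows from Lemma~\ref{lem:poincare}.

For~(c), take a constituent graph whose edges attain $\delta$, and join a
generic pair by a shortest path. This gives $\nu/2\le\nu-\mu\le M\delta/4$.
For~(d), the probability of obtaining $b$ is a color function of $(x,b)$.
\end{proof}

\section{Abelian groups of automorphisms}\label{sec:abelian}

In this section we prove Proposition~\ref{prop:abelian}. Let $\mfX$ be sparse
with no clique-like petal, and let $Y$ be a constituent graph whose edges
attain $\delta$. An arc $a=(q,x)$ has \emph{tail} $q$, \emph{head} $x$, petal
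$P(a)$ and reverse $\bar a=(x,q)$.

Let $q'\ne q$ be another neighbor of $x$. Minimality of $\delta$ gives
$|N(q)\cap N(q')|\le|N(x)\cap N(q')|$. Removing the triple intersection, we
obtain
\begin{equation}\label{eq:exchange}
|P(a)\cap N(q')|\le|P(\bar a)\cap N(q')|.
\end{equation}
By Lemma~\ref{lem:sparse}~(d), for any fixed $q$ and $q'$,
\begin{equation}\label{eq:average}
\frac1\Delta\sum_{x\sim q}|P(x,q)\cap N(q')|
\le\frac{2\delta\cdot\delta(q,q')}{n}\le2\eta\delta .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:abelian}~(a)]
Let $W$ be the set of vertices moved by an automorphism $g\ne1$; we may assume
$|W|\le n/2$. At least $\Delta|W|/M$ arcs $a=(q,x)$ leave $W$. For such an arc,
$gq$ is another neighbor of $x$, and $P(a)\setminus W\subseteq N(gq)$.
By~\eqref{eq:exchange} and~\eqref{eq:average}, the sum of $|P(a)\setminus W|$
over these arcs is at most $2\eta\delta\Delta|W|$.

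Hence there are at least $(\zeta/M-4\eta)\delta^2\Delta|W|$ triples $(a,b,b')$
in which $(b,b')$ is a generic pair in $P(a)\cap W$. Each generic pair lies in
the petals of at most $\mu\Delta$ arcs, so there are at most $|W|^2\mu\Delta$
such triples. Thus $|W|\ge\zeta\delta^2/(2M\mu)\ge\zeta n/(4M^3)$.
\end{proof}

\subsection{Stable groups}

From now on $\ell=\log^{1/3}n$, so $\eta=2^{-A\ell^2}$. Put $\xi=\eta^{1/2}$.
Let $K\le\Aut(\mfX)$ be abelian, and write $K_S$ for the pointwise stabilizer
of $S$. A vertex $b$ \emph{depends} on $S$ if $K_SK_b\ne K$. In that case the
$K_S$-orbit of $b$ is at most half as large as its $K$-orbit. If $b$ is
independent of $x$, then $K_b$ is transitive on the $K$-orbit of $x$, so
\begin{equation}\label{eq:indep}
c(b,gx)=c(b,x)\quad\text{for all }g\in K.
\end{equation}
Since $K_{gb}=K_b$, the set of vertices depending on $S$ is $K$-invariant.

Call $K$ \emph{stable} if $K\ne1$ and, for every set $S$ with $|S|\le1/\eta$,
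fewer than $\eta n$ vertices depend on $S$. If $K\ne1$ is not stable, then
passing to a suitable $K_S$ lowers the average logarithm of the orbit size of a
vertex by at least $\eta$. This can happen at most $\eta^{-1}\log n$ times. So
Proposition~\ref{prop:abelian}~(b) follows if no stable group exists.
\textbf{We assume that $K$ is stable} and derive a contradiction.

For an arc $a=(q,x)$, let $\Omega(a)$ be the $K_x$-orbit of $q$. Call $a$
\emph{active} if $|\Omega(a)|>1$. For $b\in P(a)$ put
$\sigma(a,b)=|N(b)\cap\Omega(a)|\ge1$. Note that
\begin{equation}\label{eq:determine}
\sigma(a,b)=1\quad\Longrightarrow\quad K_{x,b}\le K_q .
\end{equation}
Let $\alpha(a)$ be the fraction of $P(a)$ that depends on $x$. By
Lemma~\ref{lem:sparse}~(d), the mean of $\alpha$ over all arcs is at most
$2\eta$. The next lemma is a computation in the style of the Plotkin bound.

\begin{lemma}\label{lem:plotkin}
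For every arc $a=(q,x)$,
\[
\frac1\delta\sum_{\substack{b\in P(a)\\ b\text{ independent of }x}}(\sigma(a,b)-1)
\le\alpha(a)+\alpha(\bar a)\frac{|\Omega(a)|}{|\Omega(\bar a)|}.
\]
\end{lemma}

\begin{proof}
Write $\Omega=\Omega(a)$ and $\bar\Omega=\Omega(\bar a)$. If $g\in K_x$ and
$g'\in K_q$, then $gg'$ maps $(q,x)$ to $(gq,g'x)$, because $K$ is abelian. So
$\delta(u,v)=\delta$ for all $u\in\Omega$ and $v\in\bar\Omega$. Let $\phi$ and
$\bar\phi$ be the averages of $\one_{N(u)}$ over $u\in\Omega$ and
$u\in\bar\Omega$. We have
$\langle\one_{N(u)},\one_{N(v)}\rangle=\nu-\delta(u,v)$, so minimality of
$\delta$ gives
\[
\|\phi-\bar\phi\|^2\le\delta/|\Omega|+\delta/|\bar\Omega| .
\]

Let $Z$ be the set of vertices outside $N(x)$ that are independent of $x$.
Define $\bar Z$ likewise for $q$. By~\eqref{eq:indep}, $\bar\phi$ vanishes on
$Z$ and $\phi$ vanishes on $\bar Z$. So the left side is at least
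$\sum_Z\phi^2+\sum_{\bar Z}\bar\phi^2$. Both $Z$ and $\phi$ are
$K_x$-invariant, whence
\begin{equation}\label{eq:phi}
\sum_{b\in Z}\phi(b)^2=\sum_{b\in Z\cap N(q)}\phi(b)
=\frac1{|\Omega|}\sum_{b\in Z\cap P(a)}\sigma(a,b).
\end{equation}
Similarly $\sum_{\bar Z}\bar\phi^2\ge(1-\alpha(\bar a))\delta/|\bar\Omega|$.
Since $|Z\cap P(a)|=(1-\alpha(a))\delta$, the lemma follows.
\end{proof}

When $\bar a$ is inactive we need a different argument. A \emph{random pair}
$(a,b)$ consists of a uniform arc $a$ and a uniform $b\in P(a)$.

\begin{lemma}\label{lem:nested}
For a random pair $(a,b)$, the probability that $\bar a$ is inactive and
$\sigma(a,b)>1$ is at most $5\xi$.
\end{lemma}

\begin{proof}
Call $a=(q,x)$ \emph{nested} if $K_q\le K_x$ and
$\alpha(a),\alpha(\bar a)\le\xi$. The first condition says that $\bar a$ is
inactive. The second fails for at most a $4\xi$ fraction of arcs. For a nested
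arc and $g\in K$, consider the set $E_g=(N(q)\setminus N(gq))\setminus P(a)$.

If $g\in K_x$, then $|N(x)\cap N(q)|=|N(x)\cap N(gq)|$, so
$|E_g|=|P(\bar a)\cap N(gq)|$. By~\eqref{eq:indep}, this is at most
$\xi\delta$.

If $g\notin K_x$, then $N(x)\setminus N(gx)$ has at least $\delta$ elements.
They all depend on $x$, and hence on $q$. At most $\xi\delta$ of them lie in
$P(\bar a)$, and at most $\xi\delta$ lie in $gP(a)$. The others lie in $E_g$,
so $|E_g|\ge(1-2\xi)\delta$.

Let $(q,x)$ and $(q,x')$ be nested with $K_x\ne K_{x'}$. Apply the two
estimates to an element lying in just one of these groups. We find that the two
petals share at most $3\xi\delta$ vertices. Both lie in $N(q)$, which has size
at most $M\delta$. By inclusion--exclusion, the nested arcs with tail $q$ have
at most $2M$ different groups $K_x$, and so at most $2M$ different orbits
$\Omega(a)$.

Fix $q$ and one such orbit $\Omega$, and put $t=|\Omega|\delta/n$. Suppose that
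$f\Delta$ nested arcs with tail $q$ have orbit $\Omega$, and let $\bar\sigma$
be the mean of $\sigma(a,b)$ over these arcs and their petals. We have
$\delta(q,q')\le2\delta$ for $q'\in\Omega$, so \eqref{eq:exchange}
and~\eqref{eq:average} give
\[
f(\bar\sigma-1)\le4t .
\]
On the other hand, the function $\phi$ above has sum $\delta$ on
$V\setminus N(x)$. By~\eqref{eq:indep}, its support has size at most
$\nu+\eta n\le2\eta n$. Identity~\eqref{eq:phi} also holds for
$Z=V\setminus N(x)$, so the Cauchy--Schwarz inequality gives
$\bar\sigma\ge t/(2\eta)$.

If $f\ge16\eta$, the two bounds force $t\le4\eta$, and then
$f(\bar\sigma-1)\le16\eta$. So whatever the value of $f$, the orbit $\Omega$
contributes at most $16\eta$ to the probability, conditional on $q$. The total
is at most $4\xi+32M\eta\le5\xi$.
\end{proof}

Call $(a,b)$ \emph{typical} if either $\sigma(a,b)=1$, or $\bar a$ is active
and $\sigma(a,b)\,|\Omega(\bar a)|\le2\xi\,|\Omega(a)|$.

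\begin{corollary}\label{cor:typical}
A random pair is typical with probability at least $1-10\xi$.
\end{corollary}

\begin{proof}
Put $\rho(a)=\max\{1,|\Omega(a)|/|\Omega(\bar a)|\}$. By
Lemma~\ref{lem:plotkin} and Markov's inequality,
$\sigma(a,b)-1\le\xi\rho(a)$ except with probability $4\xi+2\eta$. If this
holds and $\sigma(a,b)\ge2$, then $\rho(a)>1$ and
$\sigma(a,b)\le2\xi\rho(a)$. Now apply Lemma~\ref{lem:nested}.
\end{proof}

\subsection{A walk on arcs}

Arcs $a=(q,x)$ and $a'=(q',x')$ form a \emph{link} if $q'\in P(a)$ and
$q\in P(a')$. To take a step from $a$, choose $q'\in P(a)$ and then a neighbor
$x'$ of $q'$, both uniformly. The walk moves to $a'=(q',x')$ if
$x'\notin N(q)$, and dies otherwise. Each link is crossed with probability
$1/(\delta\Delta)$, so the transition matrix is symmetric.

\begin{lemma}\label{lem:walk}
Start the walk at $a=(q,x)$, and let $v\in V$.
\begin{enumerate}
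\item[(a)] One step reaches an arc with head $v$ with probability at most
$2M/n$.
\item[(b)] Two steps reach a given arc with tail outside $N(q)$ with
probability at most $2M^2/(n\Delta)$.
\item[(c)] One step reaches an arc with tail outside $N(v)$ with probability at
least $|P(a)\setminus N(v)|/(2M\delta)$. In particular, the walk survives a
step with probability at least $1/(2M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:sparse}. In~(a) we need $v\notin N(q)$, and then there
are at most $2\nu\Delta/n$ choices of $q'$. In~(b) there are at most $\mu$
choices of $q'$, so the probability is at most $\mu/(\delta^2\Delta)$.

For~(c), let $Z=P(a)\setminus N(v)$. At least $\Delta|Z|/M$ arcs leave $Z$. At
most $4\eta\Delta|Z|$ of them end in $N(x)\cup N(v)$, and the others end
outside $N(q)$. The last assertion is the case $v=x$.
\end{proof}

Put $\kappa=\zeta/(200M^2)$ and $\lambda=\kappa^2/(12M^2)\ge M^{-2B-7}$. The
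\emph{density} of a set of arcs is its size divided by $n\Delta$. Let $\tau(s)$
be the set of active arcs with $|\Omega(a)|\le s$.

\begin{lemma}\label{lem:level}
For some $s$, the set $\tau=\tau(s)$ has density $\gamma\ge\eta^{1/4}$, while
$\tau'=\tau(2\xi s)$ has density at most $\lambda\gamma$.
\end{lemma}

\begin{proof}
Partition the vertices moved by $K$ according to their stabilizers. The members
of a part depend on each other, so each part has size less than $\eta n$. If an
arc leaves a part, then it or its reverse is active. By
Proposition~\ref{prop:abelian}~(a) and Lemma~\ref{lem:sparse}~(b), the set
$\tau(n)$ has density at least $\zeta/(8M^4)$.

Take the least $j\ge0$ for which $s=(2\xi)^jn$ satisfies
$|\tau(2\xi s)|\le\lambda|\tau(s)|$. Then $\gamma\ge\lambda^j\zeta/(8M^4)>0$.
So $s\ge2$, and $j\le3\ell/A$. It follows that
$\gamma\ge2^{-3(2B+7)\ell^2/A}\zeta/(8M^4)\ge\eta^{1/4}$.
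\end{proof}

A link $(a,a')$ with $a\in\tau$ is \emph{sound} if
\[
a'\in\tau,\qquad K_{x,q'}\le K_q,\qquad |P(a')\setminus N(q)|\ge\zeta\delta/4,
\]
and \emph{unsound} otherwise. Links with $a\notin\tau$ are neither.

\begin{lemma}\label{lem:sound}
A step from a uniform arc crosses an unsound link with probability at most
$3\lambda\gamma$.
\end{lemma}

\begin{proof}
Using the symmetry of the walk, we exclude four events.
\begin{enumerate}
\item[(i)] $(a,q')$ or $(a',q)$ is not typical. This has probability at most
$20\xi$.
\item[(ii)] The reverse of $a$ or of $a'$ is in $\tau'$. This has probability
at most $2\lambda\gamma$.
\item[(iii)] $x'$ depends on $\{q,x\}$, or $x$ depends on $\{q',x'\}$. By
Lemma~\ref{lem:walk}~(a), this has probability at most $4M\eta$.
\item[(iv)] $|P(a')\setminus N(q)|<\zeta\delta/4$. Then $N(q)$ contains more
than half of the generic pairs of $P(a')$. For each $a'$ there are at most
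$2\mu$ such $q$, so this has probability at most $2\mu/\delta\le4M\eta$.
\end{enumerate}
The total is at most $3\lambda\gamma$. Suppose $a\in\tau$ and none of these
events occurs. By~(i) and~(ii), $\sigma(a,q')=1$, so $K_{x,q'}\le K_q$
by~\eqref{eq:determine}. It remains to show that $a'\in\tau$.

By~(iii), $K=K_{x'}K_{q,x}$, and hence $K_x=K_{x,x'}K_{q,x}$. So $H=K_{x,x'}$
is transitive on $\Omega(a)$, and likewise on $\Omega(a')$. Some element of $H$
moves $q$. It must also move $q'$, so $a'$ is active.

The subgroup $H_q$ has index at most $s$ in $H$, and its orbit of $q'$ lies in
$N(q)$. Hence $|\Omega(a')|\le s\,\sigma(a',q)$. If $\sigma(a',q)>1$, then
typicality puts the reverse of $a'$ in $\tau'$, contrary to~(ii). So
$|\Omega(a')|\le s$.
\end{proof}

Call $a\in\tau$ \emph{good} if two steps from $a$ cross an unsound link with
probability at most $\kappa$. The transition matrix is symmetric and
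substochastic, so from a uniform start Lemma~\ref{lem:sound} applies to each of
the two steps. Hence the arcs of $\tau$ that are not good have density at most
$6\lambda\gamma/\kappa$.

Start the walk at a good arc $(q,x)$. By Lemma~\ref{lem:walk}~(c), it crosses
two sound links and reaches an arc with tail outside $N(q)$ with probability at
least
\begin{equation}\label{eq:twostep}
\Bigl(\frac1{2M}-\kappa\Bigr)\frac{\zeta}{8M}-\kappa\ge5\kappa .
\end{equation}

\subsection{Growth}

Geometric growth from a few individualized points underlies the known bounds
for Steiner designs~\cite{bw,cst}. The quantity that grows here is a measure of
the set of vertices whose fixing would fix one chosen vertex.

\begin{proof}[Proof of Proposition~\ref{prop:abelian}~(b)]
A step from a uniform arc of $\tau$ crosses a sound link to a good arc with
probability at least $1/(2M)-3\lambda-6\lambda/\kappa\ge1/(4M)$. Fix an arc
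$(q_0,x_0)\in\tau$ from which this probability is at least $1/(4M)$.

Call a set $S$ \emph{admissible} if $K_S\not\le K_{q_0}$, and put
\[
W(S)=\{b: K_{S,b}\le K_{q_0}\}.
\]
For admissible $S$, every $b\in W(S)$ depends on $S\cup\{q_0\}$. So
$|W(S)|<\eta n$, provided $|S|+1\le1/\eta$. All sets below satisfy this size
bound.

An \emph{$S$-weighting} is a function $F$ from arcs to $[0,1]$, of total mass
$|F|$, with two properties. First, it is supported on good arcs with tail in
$W(S)$. Second, the arcs with any given head have mass at most
$(2M/\kappa)|F|/n$. The set $\{x_0\}$ is admissible. By
Lemma~\ref{lem:walk}~(a), the sound steps from $(q_0,x_0)$ to good arcs give an
$\{x_0\}$-weighting of mass at least $1/(4M)$.

We claim the following. If $S$ is admissible and $F\ne0$ is an $S$-weighting,
then some admissible set $S'=S\cup\{x,x'\}$ has a weighting of mass at least
$(1+\kappa/(4M^2))|F|$. No weighting has mass above $n^2$, so the claim gives a
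contradiction after $O(M^2\kappa^{-1}\log n)=o(1/\eta)$ applications.

To prove the claim, run two steps of the walk from the measure $F$, obtaining
$a=(q,x)$, $a'=(q',x')$ and $a''=(q'',x'')$. Call the path \emph{useful} if
both links are sound, $a''$ is good, $q''\notin W(S)$, and $S\cup\{x,x'\}$ is
admissible. By~\eqref{eq:twostep}, the paths with two sound links and
$q''\notin N(q)$ have mass at least $5\kappa|F|$. Among them:
\begin{itemize}
\item those with $a''$ not good or with $q''\in W(S)$ have mass at most
$(\kappa+2M^2\eta)|F|$, by Lemma~\ref{lem:walk}~(b);
\item those with $x\in W(S)$ have mass at most $(2M/\kappa)\eta|F|$, by the
bound on heads;
\item those with $x\notin W(S)$ and $x'\in W(S\cup\{x\})$ have mass at most
$2M\eta|F|$, by Lemma~\ref{lem:walk}~(a).
\end{itemize}
So the useful paths have mass at least $2\kappa|F|$.

For vertices $x,x'$, let $T(x,x')$ be the mass of all first steps $(a,a')$ with
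these heads. Let $U(x,x')$ be the mass of the useful paths beginning with such
a step. Since $\sum T\le|F|$, we can fix $x,x'$ with
\[
U(x,x')\ge\kappa\,T(x,x')+\kappa|F|/n^2 .
\]
Then $S'=S\cup\{x,x'\}$ is admissible. Let $G(a'')$ be the mass of these useful
paths that end at $a''$. Along such a path,
\[
K_{S',q''}\le K_{S,x,q'}\le K_{S,q}\le K_{q_0},
\]
so $G$ is supported on good arcs with tail in $W(S')\setminus W(S)$.

By Lemma~\ref{lem:walk}~(a), the $G$-mass at any head is at most
$(2M/n)T(x,x')\le(2M/\kappa)|G|/n$. Applying the same lemma twice to the
reversed path, and using $F\le1$, gives $G\le(2M/n)^2$ pointwise. The supports
of $F$ and $G$ are disjoint. Hence $F+(n/2M)^2G$ is an $S'$-weighting, and its
mass is at least $(1+\kappa/(4M^2))|F|$.
\end{proof}

\section{Clique-like petals and Cameron sandwiches}\label{sec:geometry}

In this section we prove Theorem~\ref{thm:geometry}. Here $\eps$ denotes a
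quantity $M^C\zeta^{1/C}$, where $C$ is an absolute constant that may increase
from line to line but does not depend on $A$ or $B$. It is used finitely many
times. By taking $B$ large, we make every occurrence smaller than any required
fixed power of $1/M$.

\subsection{Points}

The first lemma takes the place of the clique geometries of~\cite{sw}, which
build on Metsch~\cite{metsch}. Our cliques may share more than one vertex.

\begin{lemma}\label{lem:points}
There is a set $\Pi$ of \emph{points}, on which $\Aut(\mfX)$ acts, and an
integer $1\le h\le2M$, such that the vertices are equivariantly identified with
distinct $h$-subsets of $\Pi$. With $\St(e)=\{x\in V:e\in x\}$, the following
hold.
\begin{enumerate}
\item[(a)] $|\St(e)|=(1\pm\eps)\delta$. If $e\in x$ then
$\St(e)\subseteq N(x)$, and otherwise $|\St(e)\cap N(x)|\le\mu$.
\item[(b)] At most $\eps\delta$ vertices of $N(x)$ are disjoint from $x$.
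\item[(c)] $\delta(x,y)=(|x\setminus y|\pm\eps)\delta$. In particular,
$|x\cap y|$ is a color function.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $i$ be the color of a pair with a clique-like petal, and let $P=P(q,x)$ for
any pair of color $i$. For $b\in P$, the size of $N(b)\cap P$ falls short of
$|N(b)\cap N(q)|$ by at most $\mu$. The sum $\sum_{b\in P}|N(b)\cap N(q)|$ is a
color function of $(q,x)$. So every such $P$ has at most
$\zeta\delta^2+\mu\delta\le2\zeta\delta^2$ generic ordered pairs.

For a vertex $v$, put $Z=N(v)\cap P$. Each $b\in P\setminus Z$ is generic to
$v$, so $|N(b)\cap Z|\le\mu$. Hence
$|P\setminus Z|(|Z|-\mu)\le\zeta\delta^2$. It follows that either
$|Z|\le3\zeta\delta$ or $|P\setminus Z|\le3\zeta\delta$. Let $C$ be the set of
vertices $v$ of the second kind.

The bound on generic pairs gives $|P\setminus C|\le3\zeta\delta$. For
$v,v'\in C$ we have $|N(v)\cap N(v')|>\mu$, so $C$ contains no generic pair. As
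$q\in C$, we get $C\setminus P\subseteq N(x)$. Each $b\in P$ has
$|N(b)\cap N(x)|=\mu$, so double counting gives $|C\setminus P|\le2\mu$. If
$v\notin C$, then $v$ is generic to some $b\in C\cap P$, and
$|N(v)\cap C|\le|N(v)\cap N(b)|=\mu$.

Take the distinct sets $C$ as the points, and assign to each vertex the points
containing it. This gives~(a). Distinct sets $C$ share at most $\mu$ vertices,
so a vertex has at most $2M$ points.

Any set of vertices is left and entered by equally many arcs of color $i$. By
Lemma~\ref{lem:sparse}~(b), directed balls in color $i$ grow by a factor
$1+1/M$ per step until they exceed $n/2$. So any two vertices are joined by a
directed path of color $i$ and length at most $M^2$. Take such a path from $x$
to a vertex generic to $x$. Its petals cover all but $\mu$ vertices of $N(x)$.
Replace each petal by its set $C$, and discard those that do not contain $x$.
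This loses at most $M^2(3\zeta\delta+\mu)$ further vertices, proving~(b).

By~(a) and~(b), $|N(x)\cap N(y)|=(|x\cap y|\pm\eps)\delta$. Taking $y=x$ shows
that all vertices have the same number $h\ge1$ of points, and (c) follows.
Distinct vertices have distinct point sets because $\delta(x,y)\ge\delta$.
\end{proof}

Put $p=|\Pi|=(1\pm\eps)hn/\delta\ge1/(2\eta)$. We write $x-f+e$ for the set
obtained from $x$ by replacing $f$ with $e$. Suppose the edges of a constituent
graph are such single exchanges. Then its degree satisfies
\begin{equation}\label{eq:degree}
n/(2\delta)\le\Delta\le hp,
\end{equation}
the lower bound coming from Lemma~\ref{lem:sparse}~(d).

Call distinct points $s,s'$ \emph{twins} if, for all but an $\eta$ fraction of
the pairs $(y,b)\in V^2$, some automorphism fixes $y\cup b$ pointwise and maps
$s$ to $s'$.

\begin{lemma}\label{lem:twins}
If there are no twins, then $\log|\Aut(\mfX)|\le\eta^{-2}$ and the motion is at
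least $\eta^2n$.
\end{lemma}

\begin{proof}
By a union bound over $(s,s')$, the points of some $O(\eta^{-1}\log p)$ pairs
$(y,b)$ form a base for the action on $\Pi$. This gives the first bound.

Suppose $g\ne1$ moves fewer than $\eta^2n$ vertices. If $g$ moves $e$, it moves
all but $\mu$ vertices of $\St(e)$. So at most $2h\eta^2n\le\eta n/2$ vertices
contain a moved point. Any moved point and its image are then twins.
\end{proof}

\textbf{We assume from now on that $s_0,s_0'$ are twins}, and show that $\mfX$
is a Cameron sandwich.

Consider a constituent graph whose edges attain $\delta$. At least
$\Delta\delta/(2M)\ge n/(4M)$ arcs leave $\St(s_0)$, and each outside vertex
receives at most $h$ of them. So at least $n/(4Mh)$ vertices $y\not\ni s_0$
have a neighbor $x_0\ni s_0$, and then $x_0-s_0\subseteq y$. Averaging over
these $y$, we find vertices $x_0$ and $x_0'=x_0-s_0+s_0'$ with the following
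property.
\begin{enumerate}
\item[(T)] For all but $\eps n$ vertices $b$, some automorphism fixes
$(x_0-s_0)\cup b$ pointwise and maps $s_0$ to $s_0'$.
\end{enumerate}
For the rest of the section, $Y$ is the constituent graph of $c(x_0,x_0')$. Its
edges are single exchanges, by Lemma~\ref{lem:points}~(c).

\subsection{Lines}

For $f\in x$, define the \emph{line}
$\Lambda(x,f)=\{e\notin x: x-f+e\text{ is a neighbor of }x\}$. For $e\notin x$,
let $w_x(e)$ be the number of $f\in x$ with $e\in\Lambda(x,f)$. Put
$t=|\Lambda(x_0,s_0)|$. For sets of points, write $Q\approx Q'$ if
$|Q\triangle Q'|\le\eps p$. Along an edge $x'=x-s+s'$, each $f\in x$ has a
\emph{mate} $f'\in x'$, which is $s'$ if $f=s$ and $f$ otherwise.

The automorphisms in~(T) map $\Lambda(x_0,f)$ to $\Lambda(x_0',f')$, and all
but $\eps p$ points are fixed by at least one of them. Therefore
\begin{equation}\label{eq:twinlines}
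|\Lambda(x_0,f)|=|\Lambda(x_0',f')|\quad\text{and}\quad
\Lambda(x_0,f)\approx\Lambda(x_0',f')\qquad(f\in x_0).
\end{equation}
The next two lemmas transfer this information to all edges.

\begin{lemma}\label{lem:first}
Every line has size $t\pm\eps\sqrt p$. There is an integer $k\ge1$ such that
$t\delta/n=k\pm\eps$ and, for every $x$, all but $\eps p$ points $e$ satisfy
$w_x(e)=k$.
\end{lemma}

\begin{proof}
Define $\Phi(x)=\sum_{z\sim x}\one_z-(\Delta-t)\one_x\in\mathbb Z^\Pi$. Its
entry at $e\notin x$ is $w_x(e)$, and its entry at $f\in x$ is
$t-|\Lambda(x,f)|$. Since $\langle\one_z,\one_u\rangle=|z\cap u|$ is a color
function, so is $\langle\Phi(x),\Phi(y)\rangle$. Thus
$\|\Phi(x)-\Phi(x')\|^2$ has the same value on all edges.
By~\eqref{eq:twinlines}, this value is at most $\eps p$.

The diameter is at most $M$, so $\|\Phi(x)-\Phi(y)\|^2\le\eps p$ for all $x,y$.
Taking $y$ disjoint from $x$ gives the sizes of the lines. The average of
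$\Phi(y)$ over $y\in V$ has entry $t|\St(e)|/n$ at $e$. Since
$t\delta/n\le2h$, this entry is $t\delta/n\pm\eps$. So the integer vector
$\Phi(x)$ is within squared distance $\eps p$ of the constant vector
$t\delta/n$. Let $k$ be the integer nearest to $t\delta/n$. The line sizes at a
vertex sum to $\Delta$, so \eqref{eq:degree} gives $t\delta/n\ge1/(3h)$, and
hence $k\ge1$.
\end{proof}

In particular $t\ge p/(2h)$, so $\eps p$ is small compared with $t$.

\begin{lemma}\label{lem:second}
$\Lambda(x,f)\approx\Lambda(x',f')$ for every edge $x'=x-s+s'$ and every
$f\in x$.
\end{lemma}

\begin{proof}
All edges lie in equally many triangles. This number is
$|\Lambda(x,s)\cap\Lambda(x',s')|\pm h$, so the case $f=s$ follows
from~\eqref{eq:twinlines} and Lemma~\ref{lem:first}.

For the other points, let $\one^{(2)}_x$ be the indicator vector of the
$2$-subsets of $x$, and define
$\Psi(x)=\sum_{z\sim x}\one^{(2)}_z-(\Delta-2t)\one^{(2)}_x$. The inner
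products $\binom{|z\cap u|}{2}$ are color functions, so
$\|\Psi(x)-\Psi(x')\|^2$ also has the same value on all edges. The entries of
$\Psi(x)$ are:
\begin{itemize}
\item $2t-|\Lambda(x,f_1)|-|\Lambda(x,f_2)|$ at $\{f_1,f_2\}\subseteq x$;
\item $w_x(e)-\one_{\Lambda(x,f)}(e)$ at $\{f,e\}$, where $f\in x$ and
$e\notin x$;
\item zero at pairs disjoint from $x$.
\end{itemize}
We estimate $\|\Psi(x)-\Psi(x')\|^2$ using Lemma~\ref{lem:first}. Pairs inside
$x\cup x'$ contribute at most $\eps p$. The pairs $\{s,e\}$ with
$e\notin x\cup x'$ contribute $k^2p-(2k-1)t\pm\eps p$, and so do the pairs
$\{s',e\}$. Hence
\[
\|\Psi(x)-\Psi(x')\|^2=2k^2p-2(2k-1)t
+\sum_{f\in x\cap x'}|\Lambda(x,f)\triangle\Lambda(x',f)|\pm\eps p .
\]
The sum is at most $\eps p$ for the edge $x_0x_0'$, and therefore for all
edges.
\end{proof}

\begin{lemma}\label{lem:product}
$\Pi$ has a partition into $d=h/k$ classes of a common size $m$, such that $V$
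consists of all sets with exactly $k$ points in each class. Two vertices are
adjacent in $Y$ exactly when they differ in one point.
\end{lemma}

\begin{proof}
We first show that two lines at a vertex are nearly equal or nearly disjoint.
Let $I=\Lambda(x,f_1)\cap\Lambda(x,f_2)$, where $f_1\ne f_2$. By
Lemma~\ref{lem:second}, for each $e\in I$ all but $\eps p$ points of $I$ lie in
$\Lambda(x-f_1+e,f_2)$. So unless $I\approx\emptyset$, there are distinct
$e,e'\in I$ with $e'\in\Lambda(x-f_1+e,f_2)$ and $e\in\Lambda(x-f_1+e',f_2)$.
This gives two paths from $x$ to $y=x-f_1-f_2+e+e'$. Following mates along
them, we get $\Lambda(x,f_1)\approx\Lambda(y,e)\approx\Lambda(x,f_2)$.

By Lemma~\ref{lem:first}, the lines at $x$ thus form $d=h/k$ groups of $k$
lines. The groups approximate nearly disjoint sets $Q_1,\dots,Q_d$ of size
$(1\pm\eps)t$. By Lemma~\ref{lem:second} and the diameter bound, the same sets
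serve for all $x$. Say that $f$ has \emph{type} $j$ in $x$ if
$\Lambda(x,f)\approx Q_j$. Mates have the same type.

We next show that the type of a point does not depend on the vertex. Choose a
uniform arc $(y,x)$, say $x=y-f+e$. The incidence $(x,e)$ is nearly uniform,
and with probability at least $1-\eps$ the point $e$ lies in the set $Q_j$ of
its type. So in all but $\eps n$ vertices, every point lies in the set of its
type. Hence $n\le(1+\eps)t^h/k!^d$, and every point $e$ satisfies
\[
|\St(e)|\le(1+\eps)\frac{kn}{t}\le(1+\eps)L,\qquad\text{where }
L=\frac{t^{h-1}}{(k-1)!\,k!^{d-1}} .
\]
Now let $e$ have type $j$ in $x$. Replace the other points of $x$ by points
outside $x$, in a fixed order, along edges of $Y$. There are at least
$(1-\eps)t^{h-1}$ ways to do so. Since types are preserved, each resulting
vertex arises at most $(k-1)!\,k!^{d-1}$ times. So $e$ has type $j$ in at least
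$(1-\eps)L$ vertices, which leaves no room for a second type.

The types therefore partition $\Pi$ into $d$ classes. Each vertex has $k$
points in each class, and edges exchange points within a class. In particular
$w_x(e)\le k$. For generic $(x,b)$, the sum $\sum_{e\in b}w_x(e)$ counts the
neighbors of $x$ that meet $b$, so it is a constant. By Lemma~\ref{lem:first}
it equals $hk$ for most $b$, and so it always does.

By Lemma~\ref{lem:points}~(a), every $e\notin x$ lies in a vertex generic to
$x$. Hence $w_x(e)=k$ for all $e\notin x$: every exchange within a class
produces a neighbor. This determines $V$ and $Y$. An edge in a class of size
$m$ lies in $m-2$ triangles, so the classes have equal size.
\end{proof}

\subsection{Colors}

We now have $\Delta=h(m-k)$, and $m$ is much larger than $h$.

\begin{lemma}\label{lem:disjoint}
Two vertices are generic if and only if they are disjoint.
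\end{lemma}

\begin{proof}
Generic vertices are disjoint by Lemma~\ref{lem:points}~(a). The vertices
disjoint from $x$ induce a connected subgraph of $Y$. So if the converse fails,
some $b$ generic to $x$ has a neighbor in $N(x)$ that is disjoint from $x$. By
coherence, every $b$ generic to $x$ has one. Then $N(x)$ contains at least
$n_1/\Delta\ge\delta/(3h^2)$ vertices disjoint from $x$, contradicting
Lemma~\ref{lem:points}~(b).
\end{proof}

\begin{lemma}\label{lem:intersection}
The color $c(x,y)$ depends only on the set $x\cap y$.
\end{lemma}

\begin{proof}
Call $(x,x',y)$ \emph{bad} if $x\sim x'$ and $|x\cap y|=|x'\cap y|$, but
$c(x,y)\ne c(x',y)$. Fix a color $j$. Choose $y$ uniformly with $c(x_0,y)=j$.
Then choose $b$ uniformly among the vertices that are disjoint from $x_0$ and
contain $y\setminus x_0$. By coherence and Lemma~\ref{lem:disjoint}, $b$ is
uniform in $V\setminus N(x_0)$.

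So with probability at least $1-\eps$ there is an automorphism $g$ as in~(T).
Since $g$ moves $s_0'$, we have $s_0'\notin b$, and hence $s_0'\notin y$. If
$|x_0\cap y|=|x_0'\cap y|$, then also $s_0\notin y$, so $g$ fixes $y$ and
$c(x_0',y)=j$. Thus $(x_0,x_0',y)$ is bad for at most $\eps n_j$ of these $y$.
Using $g^{-1}$, the same holds for the reverse arc, and by coherence it holds
for every arc. By double counting and coherence, each pair $(x,y)$ of color $j$
has at most $\eps\Delta$ vertices $x'$ with $(x,x',y)$ bad. This bound does not
depend on $j$.

Now let $x'=x-s+s'$ with $s,s'\notin y$. At least $m-3h\ge\Delta/(2h)$ vertices
$z=x-s+e$ are adjacent to both $x$ and $x'$ and have $z\cap y=x\cap y$. For one
of them, neither $(x,z,y)$ nor $(x',z,y)$ is bad. Hence $c(x,y)=c(x',y)$. Such
exchanges connect all vertices having a given intersection with $y$, and the
same argument applies to the second coordinate.

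Finally, if $x\cap y=x'\cap y'=Z$, choose a vertex $z$ meeting both $y$ and
$y'$ exactly in $Z$. Then $c(x,y)=c(z,y)=c(z,y')=c(x',y')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geometry}]
By Lemma~\ref{lem:twins} we may assume that twins exist. Then
Lemma~\ref{lem:product} identifies $V$ with the vertex set of
Definition~\ref{def:sandwich}, and we can write $c(x,y)=F(x\cap y)$.

To show that the profile determines the color, we use a complementation
argument from~\cite{eberhard}. Let $Z\subseteq x$, and choose $z$ with
$x\cap z=x\setminus Z$. There are vertices $y$ disjoint from $z$ with
$|x\cap y|=|Z|$, and all of them have $x\cap y=Z$. By coherence,
$F(x\setminus Z)$ therefore determines $F(Z)$. Exchanging a point of $Z$ for a
point of the same class outside $x$ does not change $x\setminus Z$, so it does
not change $F(Z)$. Hence $F(Z)$ depends only on the number of points of $Z$ in
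each class.

It remains to show that the color determines the profile, viewed as a partition
of the integer $u=|x\setminus y|$. We use induction on $u$. Consider the
neighbors $z$ of $x$ with $|z\setminus y|=u-1$. For $u=2$, the partitions $(2)$
and $(1,1)$ have four and two such neighbors. For $u\ge3$, the color of $(x,y)$
determines the set of colors $c(z,y)$, and so by induction the set of
partitions obtained by lowering one part. If this set has at least two members,
the profile is their entrywise maximum. Otherwise its nonzero parts are all
equal, and since $u\ge3$ the single member determines it.
\end{proof}

\section{Permutation groups}\label{sec:groups}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
A group of order $2^f$ has at most $2^{f^2}$ automorphisms. So if a normal
subgroup of order $2^f$ contains its centralizer, the whole group has order at
most $2^{f+f^2}$. This applies to a maximal abelian normal subgroup of a
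nilpotent group. Hence the nilpotent subgroups of $G$ have order at most
$2^{2a^2}$.

A permutation group of even order interchanges two points, and their pointwise
stabilizer has even index. By the bound on Sylow $2$-subgroups, fixing at most
$4a^2$ points leaves a subgroup $H\le G$ of odd order.

Let $T$ be a nonabelian composition factor of $H$. A stabilizer chain of $H$
induces a chain from $T$ to $1$ with indices at most $n$. So $T$ has a faithful
primitive action of degree $n'\le n$. Since $|T|$ is odd, no off-diagonal color
of $\mfX(T)$ is symmetric, and $n_1\le n'/2$. By Theorem~\ref{thm:dist}, $T$
has a base of size $2^{O(\sqrt{\log n})}$. So
$\log|T|\le2^{O(\sqrt{\log n})}$.

The generalized Fitting subgroup $F^*(H)$ contains its centralizer. It is the
product of the nilpotent group $F(H)$ and pairwise commuting components, and
$F^*(H)/F(H)$ is the direct product of their simple
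quotients~\cite[\S31]{aschbacher}. Choosing a noncentral element in each
component generates an abelian group, so there are at most $a$ components. Thus
$f=\log|F^*(H)|\le2a^2+a\,2^{O(\sqrt{\log n})}$, and
$\log|G|\le4a^2\log n+f+f^2$.
\end{proof}

As noted in~\cite{eberhard}, the passage from sandwiches to groups follows from
Wilmes~\cite[Theorem~8.2.1]{wilmes}. We include a short proof.

\begin{proof}[Proof of Corollary~\ref{cor:group}]
Suppose $|G|$ exceeds the bound. By Theorem~\ref{thm:main}, $\mfX(G)$ is a
Cameron sandwich. So $G\le S_m\wr S_d$ acts on $d$ classes of $m$ points, and
$m>d+6$ because $d\le\log n$. By primitivity, the pairs whose profile sums to
$1$ form a single color, and hence a single $G$-orbit. So $G$ is transitive on
the classes, and the stabilizer of a class induces a doubly transitive group
$H$ on it.

Pyber~\cite{pyber} proved by elementary means that a doubly transitive group of
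degree $m$ not containing $A_m$ has order $\exp(O(\log^3m))$. As
$|G|\le d!\,|H|^d$, we get $H\ge A_m$. The group $G_0=G\cap S_m^d$ induces a
normal subgroup of $H$ of index at most $d!$, which therefore contains $A_m$.
So the derived subgroup $G_0'$ is a subdirect product in $A_m^d$.

A proper subdirect product of nonabelian simple groups acts diagonally on two
of the factors. So if $G_0'\ne A_m^d$, some pairs of classes are matched by
$G_0'$-equivariant bijections. These bijections are unique, so $G$ permutes the
matched pairs of points. But the number of matched pairs inside a vertex is not
constant, contradicting the transitivity of $G$.
\end{proof}

\section{Conclusion}

For every $\eps>0$, the sufficiently large PCCs with at least $\exp(n^\eps)$
automorphisms are Cameron sandwiches. In particular they are association
schemes, which answers Question~1 of Sun and Wilmes~\cite{sw}, and their
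automorphism groups are transitive.

The quasipolynomial form of Eberhard's conjecture remains open. Our proof loses
more than polylogarithmic factors in two places. Lemma~\ref{lem:holes} requires
$\log(1/\theta)$ to be of order at least $\sqrt{\log n}$, and
Lemma~\ref{lem:level} applies the pigeonhole principle to orbit sizes.
Balancing the two gives the exponent $2/3$. A natural next step is the
following.

\begin{question}
Does every PCC satisfy $D\ge(n-n_1)/(\log n)^{O(1)}$?
\end{question}

Sun and Wilmes proved their bound in a stronger form, by individualization and
color refinement. Our argument uses the automorphisms themselves and does not
give that conclusion.

\begin{question}
If a PCC is not a Cameron sandwich, can one individualize $n^{o(1)}$ vertices
so that color refinement separates all vertices?
\end{question}

\end{document}
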